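\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\EE{\mathbb{E}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\sA{\mathcal{A}}
\newcommand\sB{\mathcal{B}}
\newcommand\sC{\mathcal{C}}
\newcommand\sG{\mathcal{G}}
\newcommand\sN{\mathcal{N}}
\newcommand\sT{\mathcal{T}}
\newcommand\bd{\mathbf{d}}
\newcommand\tX{\widetilde{X}}
\newcommand\hX{\widehat{X}}
\newcommand\hZ{\widehat{Z}}
\newcommand\su{\mathfrak{su}}
\newcommand\SU{\operatorname{SU}}
\newcommand\PU{\operatorname{PU}}
\newcommand\ch{\operatorname{ch}}
\newcommand\ind{\operatorname{ind}}
\newcommand\rank{\operatorname{rank}}

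\begin{document}

\title[$\SU(3)$ instantons and the Rokhlin invariant]
{Periodic Ends, SU(3) Instantons, and the Rokhlin Invariant of a Homotopy
$S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The aim of this article is to show that every smooth four-manifold homotopy
equivalent to $S^1\times S^3$ has Rokhlin invariant zero: see Theorem
\ref{thm:Main}. Surgery theory, if it were valid for smooth four-manifolds,
would produce such a manifold with Rokhlin invariant one. Whether this `fake
$S^1\times S^3$' exists is a long-standing question \cite{Scharlemann},
\cite{FO}, \cite{RSSurvey}, \cite{MRS}.

The question is closely tied to the comparison of Donaldson and
Seiberg-Witten theory. When $b^+>1$, that comparison is Witten's conjecture
\cite{Witten}. Pidstrigach and Tyurin proposed to prove it using the moduli
space of $\PU(2)$ monopoles, which carries a circle action whose fixed points
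are instantons and Seiberg-Witten monopoles \cite{PT}, \cite{OT}, \cite{FL}.
Feehan \cite{Feehan} showed that, for generic geometric parameters, this
space is smooth away from the fixed points. For a homology $S^1\times S^3$,
the counterpart of Witten's conjecture is the identity
$\lambda_{SW}=-\lambda_{FO}$ conjectured by Mrowka, Ruberman, and Saveliev
\cite{MRS}. Their Seiberg-Witten invariant $\lambda_{SW}$ reduces modulo two
to the Rokhlin invariant. The invariant $\lambda_{FO}$ of Furuta and Ohta
\cite{FO} counts irreducible flat $\SU(2)$ connections, and so vanishes when
$\pi_1=\ZZ$. Theorem \ref{thm:Main} is the principal topological consequence
predicted by this conjecture, and by the earlier conjecture of \cite{FO} that
$\lambda_{FO}$ lifts the Rokhlin invariant.

We prove that consequence directly; we do not prove the two conjectures for a
general homology $S^1\times S^3$. We keep the mechanism of the $\PU(2)$
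monopole program, but replace the spinor by the off-diagonal part of an
$\SU(3)$ connection. In the resulting moduli space, the only fixed points of
the circle action are the $\SU(2)$ instantons.

\subsection{The Rokhlin invariant}
By a \emph{homotopy $S^1\times S^3$} we mean a closed, connected, oriented,
smooth four-manifold $X$ with $\pi_1(X)\cong\ZZ$ and Euler characteristic
zero. Such a manifold is homeomorphic to $S^1\times S^3$
\cite[Theorem 10.7A]{FQ}. A \emph{cross-section} of $X$ is a closed,
connected, oriented, smooth hypersurface $Y$ which generates $H_3(X;\ZZ)$. It
lifts to the universal cover $\tX$, whose unique spin structure induces one
on $Y$. If $V$ is a compact, smooth, spin four-manifold with spin boundary
$Y$, then the signature $\sigma(V)$ is divisible by eight, and the
\emph{Rokhlin invariant}
$$
\rho(X):=\sigma(V)/8 \pmod 2
$$
is independent of $Y$ and $V$; see \cite{RSSurvey}.

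\subsection{Statement of results}

\begin{thm}\label{thm:Main}
If $X$ is a smooth homotopy $S^1\times S^3$, then $\rho(X)=0$.
\end{thm}

By contrast, Freedman \cite{Freedman} constructed a smooth manifold properly
homotopy equivalent to $\RR\times S^3$ which has the Poincar\'e sphere as a
cross-section. Scharlemann \cite{Scharlemann} realized the non-trivial
invariant after a connected sum with $S^2\times S^2$.

\begin{cor}\label{cor:Main}
\begin{enumerate}
\item Every smooth homotopy $S^1\times S^3$ is smoothly $s$-cobordant to
$S^1\times S^3$.
\item An integral homology three-sphere $Y$ with Rokhlin invariant one admits
no smooth, simply connected homology cobordism to itself. In particular,
$Y\#(-Y)$ bounds no smooth, contractible four-manifold.
\item A smooth two-knot in $S^4$ whose complement has fundamental group $\ZZ$
has Rokhlin invariant zero.
\end{enumerate}
\end{cor}

The second assertion answers a question of Akbulut
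\cite[Problem 4.49]{Kirby}.

\subsection{Outline of the proof}
Consider the instantons of charge one over $\tX$, with a periodic metric. For
the group $\SU(2)$ they form a space of expected dimension five with a collar
$\tX\times(0,\lambda_0)$. Fixing the center of mass along $\tX$ and
perturbing, we obtain a compact four-manifold $Z$ with boundary $-Y$. We show
that $Z$ is spin, compatibly with $Y$, and has signature zero. There are two
steps.
\begin{enumerate}
\item The $\SU(2)$ instantons are the fixed points of a circle action on a
space of $\SU(3)$ instantons. Their virtual normal bundle $\sN$ has rank
zero, and localization gives $\ch_2(\sN)=0$ (Theorem \ref{thm:Filling}).
\item For a suitable spin manifold $V$ bounded by $Y$, the index theorem for
families shows that $\hZ=V\cup Z$ is spin and that
$3\sigma(\hZ)+2\ch_2(\sN)[\hZ]=3\sigma(V)$ (Theorem \ref{thm:Index}).
\end{enumerate}
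Rokhlin's theorem for $\hZ$ then completes the proof. Here $\ch_j$ denotes
the component of the Chern character of degree $2j$.

In \S\ref{sec:Moduli} we treat decay and compactness over $\tX$. In
\S\ref{sec:Collar} we describe the collar and the deformation complexes along
it. The two steps are carried out in \S\ref{sec:Circle} and
\S\ref{sec:Index}.

\subsection{Other approaches}
For products $S^1\times Y$, Theorem \ref{thm:Main} is Casson's theorem
\cite{AM} that a homotopy three-sphere has Rokhlin invariant zero. Ruberman
and Saveliev \cite{RSTori} proved the conjecture of Furuta and Ohta for
mapping tori of finite-order diffeomorphisms of homology spheres. Lin,
Ruberman, and Saveliev \cite{LRS} expressed $\lambda_{SW}$ through monopole
Floer homology when there is a rational homology sphere cross-section. The
comparison of instanton and Heegaard Floer groups is the subject of the
recent preprints \cite{BLSY}, \cite{SHI}. Our argument uses no Floer homology
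and places no condition on the cross-section.

Gauge theory on manifolds with periodic ends is due to Taubes
\cite{TaubesPeriodic}, who proved Corollary \ref{cor:Main}(2) for homology
spheres bounding suitable non-standard definite manifolds. Further classes of
homology spheres were treated by Daemi \cite{Daemi} and by Nozaki, Sato, and
Taniguchi \cite{NST}. The use of the charge-one moduli space as a cobordism
is Donaldson's \cite{DonApp}, and \S\S\ref{sec:Moduli}--\ref{sec:Collar}
adapt the analysis in \cite{TaubesPeriodic}, \cite{DonApp}, and
\cite[Chapter 7]{DK}. The inclusion $\SU(2)\subset\SU(3)$ was used for other
purposes in \cite{DonOrient} and \cite{BH}. Where \cite{Feehan} obtains
transversality from generic metrics, we use a finite-dimensional equivariant
stabilization and localize in the manner of \cite{GP}. This is possible
because our moduli space is automatically regular near its only end.

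\section{Instantons over the universal cover}\label{sec:Moduli}
In this section we set up the moduli space and show that it can fail to be
compact only through translation and bubbling.

Fix $X$, a cross-section $Y$, and a spin structure on $X$. Choose a metric on
$X$ for which the Dirac operator is invertible. Since $\sigma(X)=0$, a
generic metric has this property \cite{Maier}. Choose a smooth function
$f:\tX\to\RR$ which increases by one under the generating deck
transformation and has $Y=f^{-1}(0)$ as a regular level set. We orient $Y$ as
the boundary of $\{f\le0\}$.

We also fix a homeomorphism $X\cong S^1\times S^3$. An open subset of $\tX$
corresponding to $(a,b)\times S^3$ is called a \emph{slab}. Slabs are simply
connected, and the end compactification of $\tX$ is homeomorphic to $S^4$.

\subsection{Deformation complexes}
Let $W$ be an oriented Riemannian four-manifold which, outside a compact set,
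is a finite (possibly empty) union of ends of $\tX$. We write
$L^p_{k,\delta}$ for the Sobolev spaces with weight $e^{\delta|f|}$. Let
$\Xi\to W$ be a Euclidean or Hermitian bundle, trivialized over the ends. Let
$A$ be a connection on $\Xi$ whose connection form over the ends lies in
$L^2_{3,\delta}$. We denote by $\sC(W,\Xi)$ the sequence
$$
C^0\xrightarrow{\ d_A\ }C^1=L^2_{k,\delta}(\Lambda^1\otimes\Xi)
\xrightarrow{\ d_A^+\ }C^2=L^2_{k-1,\delta}(\Lambda^+\otimes\Xi).
$$
Here $C^0$ consists of the sections which differ from a constant on each end
by an element of $L^2_{k+1,\delta}$. We take $k=3$ for the non-linear theory
and $k=1$ when discussing indices.

The sequence is a complex only if $F_A^+=0$, but $d_A^+d_A$ is always
compact. Put $H^0=\ker d_A$. We call the sequence \emph{Fredholm} if $d_A$
has a bounded left inverse $\Gamma:C^1\to C^0/H^0$ and
\begin{equation}\label{eq:Rollup}
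(\Gamma,d_A^+):C^1\to C^0/H^0\oplus C^2
\end{equation}
is a Fredholm operator. This condition does not depend on $\Gamma$, and the
possible $\Gamma$ form an affine space. A compact family of Fredholm
sequences with $\dim H^0$ constant therefore has an index bundle $\ind\sC$,
namely that of \eqref{eq:Rollup}. For a single complex it is $H^1-H^2$. We
write $\chi(\sC)=\rank\ind\sC-\dim H^0$.

\begin{lem}\label{lem:Linear}
For all small $\delta>0$, the sequences $\sC(W,\Xi)$ are Fredholm. The
untwisted complex $\sC(\tX,\RR)$ has $H^0=\RR$ and $H^1=H^2=0$. Moreover,
two-forms $\omega\in L^2_1$ on $\tX$ satisfy
\begin{equation}\label{eq:Gap}
\|\omega\|_{L^2}\le C\|(d+d^*)\omega\|_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\CC_\zeta$ be the flat line bundle over $X$ with holonomy
$\zeta\in\CC^*$. We have $H^2(X;\CC_\zeta)=0$ for all $\zeta$, so
\eqref{eq:Gap} follows by Fourier decomposition over $|\zeta|=1$.

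For $\zeta\ne1$ all the groups $H^*(X;\CC_\zeta)$ vanish. By Hodge theory,
the complex $(d,d^+)$ on $X$ twisted by $\CC_\zeta$ is exact when $|\zeta|=1$
and $\zeta\neq1$. The set of $\zeta$ for which it is not exact is analytic,
hence discrete. This set therefore misses the circles
$|\zeta|=e^{\pm\delta}$ for small $\delta>0$. Exactness on these circles is
Taubes' criterion for the Fredholm property
\cite[\S\S3--4]{TaubesPeriodic}.

If $a\in C^1$ and $d^+a=0$, then $da=0$ by Stokes' theorem, and so $a=d\xi$
with $\xi\in C^0$. Finally, \eqref{eq:Gap} persists with a small weight, so
$d^+$ has no cokernel.
\end{proof}

Let $E\to\tX$ be an $\SU(2)$ bundle, trivialized over the ends, with relative
Chern number $c_2=1$, and put $E_3=E\oplus\CC$. Thus
$\su(E_3)=\su(E)\oplus\RR\oplus E$. By excision \cite[\S7.1]{DK}, inserting a
unit of charge into a trivial bundle raises $\chi$ by $8$ when $\Xi=\su(E)$,
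and by $2$ over $\CC$ when $\Xi=E$. Hence, over $\tX$,
\begin{equation}\label{eq:Indices}
\chi(\sC(\su(E)))=5,\qquad \chi(\sC(E))=0,\qquad \chi(\sC(\su(E_3)))=4.
\end{equation}

Let $\sA_2\subset\sA_3$ be the affine spaces of $L^2_{3,\delta}$ special
unitary connections on $E$ and $E_3$. Let $\sG_2\subset\sG_3$ be the gauge
groups with Lie algebras $C^0$; their elements have arbitrary limits at the
two ends. These are Hilbert Lie groups, acting properly and with the usual
slices \cite[\S7]{TaubesPeriodic}.

A parallel splitting of $E$ or $E_3$ extends to the end compactification
$S^4$, over which line bundles are trivial. So every connection in $\sA_2$ is
irreducible. Likewise, a reducible connection in $\sA_3$ is the sum of an
irreducible rank-two connection of charge one and a connection on a trivial
line bundle. We set
$$
M=\{A\in\sA_3:F_A^+=0\}/\sG_3 .
$$
By Lemma \ref{lem:Linear}, the line bundle summand of a reducible point of
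$M$ carries the product connection. Thus the reducible points of $M$ are
exactly the $\SU(2)$ instantons.

\subsection{Decay and compactness}

\begin{lem}\label{lem:Decay}
There are $\varepsilon_0,\delta_0>0$ with the following properties. Let $A$
be an anti-self-dual $\SU(3)$ connection over $\tX$ with energy at most
$8\pi^2$, and let $e_j$ be its energy over $\{j\le f\le j+1\}$.
\begin{enumerate}
\item If $e_j<\varepsilon_0$ for all $j$, then $A$ is flat.
\item If $e_j<\varepsilon_0$ for all $j\ge n$, then over $\{f\ge n+C\}$ there
is a gauge in which $A=d+a$, with $|\nabla^ka|\le C_ke^{-\delta_0(f-n)}$ for
all $k$. The analogous statement holds on the other end.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega\Subset\Omega'$ be slabs. If $A$ has small energy over $\Omega'$,
then there is a gauge over $\Omega$ in which
\begin{equation}\label{eq:SlabGauge}
\|a\|_{C^k(\Omega)}\le C_k\|F_A\|_{L^2(\Omega')}.
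\end{equation}
Indeed, Uhlenbeck's theorem \cite{Uhlenbeck} gives such gauges over small
balls, and their transition functions are within $O(\|F_A\|_{L^2})$ of
constants. As slabs are simply connected, these constants can be taken to be
the identity, and the gauges can then be patched together.

Choose a periodic partition of unity $\sum\phi_j^2=1$ by compactly supported
functions of $f$ with small gradients. Apply \eqref{eq:Gap} to each
$\phi_j\omega$ in the gauge \eqref{eq:SlabGauge}, and sum. If $\varepsilon_0$
is small, we obtain
$$
\|\omega\|_{L^2}\le C\|(d_A+d_A^*)\omega\|_{L^2}.
$$
This holds for all $\omega$ in case (1), and for $\omega$ supported in
$\{f\ge n+C\}$ in case (2). Since $(d_A+d_A^*)F_A=0$, assertion (1) follows.

For (2), take $\omega$ to be $e^{\delta_0\min(f-n,m)}F_A$ times a cutoff
function. If $\delta_0$ is small, the term containing the derivative of the
exponential can be absorbed. Letting $m\to\infty$ bounds
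$e^{\delta_0(f-n)}F_A$ in $L^2$. Now apply \eqref{eq:SlabGauge} to a periodic
sequence of overlapping slabs. After constant changes of gauge, the
transition functions are exponentially close to the identity, and we can
patch.
\end{proof}

From now on $\delta<\delta_0$. Lemma \ref{lem:Decay} shows that an instanton
of energy at most $8\pi^2$ has integral charge, so it is either flat or
defines a point of $M$. The \emph{center of mass}
$$
c(A)=\frac1{8\pi^2}\int_{\tX}f\,|F_A|^2
$$
is a smooth, gauge-invariant function on $\sA_3$.

\begin{prop}\label{prop:Compact}
Let $[A_i]$ be a sequence in $M$ with $c(A_i)$ bounded. Then a subsequence
either converges in $M$, or concentrates all of its energy at one point of
$\tX$ and converges to the product connection elsewhere. In both cases the
decay on the ends is uniform.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Decay}(1) we can translate each $A_i$ so that
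$e_0\ge\varepsilon_0$. Pass to an Uhlenbeck limit over compact sets. Its
total charge, including bubbles, is a positive integer and hence is one. So
no energy escapes along the ends, and Lemma \ref{lem:Decay}(2) applies
uniformly. This proves the alternative for the translated sequence. It also
shows that the centers of mass of that sequence are bounded, so the
translations were bounded.
\end{proof}

\section{Concentrated connections}\label{sec:Collar}
Our goal here is to describe the end of $M$ (Proposition \ref{prop:Collar})
and to trivialize the index bundles along it (Proposition \ref{prop:Exact}).
The trivializations must survive the replacement of $\tX$ by a closed
manifold in \S\ref{sec:Index}, so we allow some generality.

\subsection{Splicing, centers, and scales}
Suppose that $W$ is spin and $z\in W$. Let $I$ be the standard instanton on
$T_zW$ with center zero and scale one. In the radial gauge from infinity it
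is a connection on the product bundle with fiber $S_z^+$, and its connection
form is $O(|y|^{-3})$. Cut this form off between the radii $R$ and $2R$, and
transplant the result by $y\mapsto\exp_z(\lambda y)$. This gives the
\emph{spliced connection} $A'=A'_{z,\lambda}$ on $W$. Outside the ball
$B(z,2R\lambda)$ it is the product connection with fiber $S^+_z$.

We always take $R$ large, and then $\lambda$ small depending on $R$. In the
coordinate $y$ we then have
\begin{equation}\label{eq:Error}
|F^+_{A'}|\le CR^{-4},\qquad \operatorname{supp}F^+_{A'}\subset\{|y|\le2R\}.
\end{equation}

Fix a non-zero, smooth, radial, non-increasing function $\psi$ on $\RR^4$
with compact support. For a connection $A$, consider the equations
$$
\int\nabla\psi(y)\,|F_A|^2=0,\qquad
\int\psi(y)\,|F_A|^2=\int_{\RR^4}\psi\,|F_I|^2
$$
for $(z,\lambda)$, where $y=\lambda^{-1}\exp_z^{-1}(\cdot)$. Since $|F_I|^2$
is radial and strictly decreasing, $(0,1)$ is a non-degenerate solution when
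$A=I$.

Call $A$ \emph{concentrated} if its energy measure is close, in total
variation, to that of some spliced connection. By the implicit function
theorem, the equations then have a unique solution near the parameters of
that spliced connection. This solution is the \emph{center} $z(A)$ and
\emph{scale} $\lambda(A)$; compare \cite{DonApp}. They are smooth,
gauge-invariant functions of $A$. Set
$$
\ell_A=\lambda^{-1}(dz,d\lambda)_A:C^1\to T_zW\oplus\RR,
$$
where nearby tangent spaces are identified by parallel transport. Then
$\ell_Ad_A=0$. Moreover, $\ell_A(a)$ is the integral of
$\langle F_A,d_Aa\rangle$ against a uniformly bounded function supported
within distance $O(\lambda)$ of $z$.

For $\Xi=\su(E)$ or $\su(E_3)$ we write $T_\Xi=T_zW\oplus\RR$. For $\Xi=E$ we
put $T_\Xi=0$ and $\ell_A=0$.

\subsection{Right inverses}
A \emph{background} consists of a spin manifold $W$ as above, possibly
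disconnected, a compact set $K\subset W$, and a complex. The complex is
obtained from $\sC(W,\RR)$ by adding to its differentials terms of order zero
with compact support disjoint from $K$. We require that $H^1=0$, and that for
each $z\in K$ some element of $H^0$ is non-zero at $z$. We also choose a
space $H$ of smooth forms complementary to the range of $d^+$. The main
example is $\sC(\tX,\RR)$, with $H=0$; the others appear in
\S\ref{subsec:Excision}.

For $z\in K$, let $\Xi_z$ be the representation space associated with
$S^+_z$. Tensor the background with $\Xi_z$ and insert $A'_{z,\lambda}$ near
$z$. Over $\tX$ we also allow perturbations $A=A'+b$, measured by
$$
\|b\|_*=\|b\|_{L^4_{0,\delta}}+\|d_{A'}b\|_{L^2_{0,\delta}}.
$$
For the other backgrounds we take $A=A'$.

Choose radial cutoff functions about $z$ as follows. The function $\gamma$
equals one on $B(z,\lambda^{1/2})$ and is supported in
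$B(z,2\lambda^{1/2})$. The function $\beta_1$ equals one on the support of
$\gamma$ and is supported in $B(z,\lambda^{1/4})$. The function $\beta_2$
equals one on the support of $1-\gamma$ and vanishes on $B(z,\lambda^{3/4})$.
Using logarithmic cutoffs, we arrange that $\|d\beta_i\|_{L^4}\to0$ as
$\lambda\to0$. Define
$$
\bd_A:C^1\oplus(H\otimes\Xi_z)\to C^2\oplus T_\Xi,\qquad
\bd_A(a,h)=(d_A^+a+\beta_2h,\ \ell_Aa).
$$

\begin{lem}\label{lem:Inverse}
Suppose that $R$ is large, $\lambda$ is small depending on $R$, and $\|b\|_*$
is small. Then $\bd_A$ has a right inverse $P_A$, depending continuously on
the data, such that $(a,h)=P_A(\eta,v)$ satisfies
$$
\|a\|_*+|h|\le C(\|\eta\|_{L^2_{0,\delta}}+|v|).
$$
The constant is independent of $R$, $\lambda$, $z$, and $b$. The assertion
holds uniformly over a compact family of backgrounds with $\dim H$ constant.
\end{lem}

\begin{proof}
We follow \cite[\S7.2.2]{DK}. Over $S^4=T_zW\cup\{\infty\}$, the operator
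$d_I^+$ is onto in every representation, by the Weitzenb\"ock formula
\cite{AHS}. The operator $(d_I^+,\ell_I)$ is also onto, as one sees by
translating and dilating $I$. Let $P_I$ be a right inverse for it which is
equivariant under rotations. Let $P_0$ be a right inverse for the map
$(a,h)\mapsto d^+a+h$ of the background. Put
$$
P'(\eta,v)=\beta_1P_I(\gamma\eta,v)+\beta_2P_0((1-\gamma)\eta),
$$
where $\beta_2$ multiplies only the one-form component.

The $L^4$ norm of a one-form and the $L^2$ norm of a two-form are conformally
invariant, so $P'$ satisfies the stated bound. By H\"older's inequality, the
operator norm of $\bd_AP'-1$ is at most a constant times
$$
\|d\beta_1\|_{L^4}+\|d\beta_2\|_{L^4}+R^{-2}+\lambda^{1/2}+\|b\|_* .
$$
The third term accounts for the difference between $A'$ and $I$. The fourth
accounts for the deviation of the metric from the Euclidean one on
$B(z,\lambda^{1/4})$. Take $P_A=P'(\bd_AP')^{-1}$.
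\end{proof}

\subsection{The collar}
Over $\tX$, write $P\eta=P_{A'}(\eta,0)$. The equation
$F^+(A'+b+P\eta)=\omega$ reads
\begin{equation}\label{eq:Fixed}
\eta+[b\wedge P\eta]^++(P\eta\wedge P\eta)^+=\omega-F^+(A'+b).
\end{equation}
Suppose that $\|b\|_*$ and $\|\omega\|_{L^2_{0,\delta}}$ are small. By Lemma
\ref{lem:Inverse}, \eqref{eq:Error}, and the contraction mapping principle,
\eqref{eq:Fixed} has a unique small solution. We write
$$
\Theta(b,\omega)=A'+b+P\eta
$$
for the resulting connection. By uniqueness, $\Theta(b,\omega)=A'+b$ whenever
$F^+(A'+b)=\omega$.

For smooth data, $\Theta(b,\omega)$ is smooth and varies continuously;
compare \cite[\S7.2.3]{DK}. To see this, take $P_0$ and $P_I$ to be
pseudodifferential, and regard \eqref{eq:Fixed} as a linear equation for
$\eta$ by freezing one factor $P\eta\in L^4$. The linear operator is bounded
on $L^p$ for $p$ near $2$ and is invertible for $p=2$, so it is invertible
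for $p$ near $2$. Thus $\eta\in L^p$ for some $p>2$, and the usual bootstrap
applies.

\begin{prop}\label{prop:Collar}
For small $\lambda_0$, let $M_0\subset M$ be the set of concentrated
instantons of scale less than $\lambda_0$. Every point of $M_0$ is reducible
and has $H^2=0$ in $\sC(\tX,\su(E_3))$. The map
$$
(z,\lambda):M_0\to\tX\times(0,\lambda_0)
$$
is a diffeomorphism. Every bubbling sequence in $M$ eventually lies in $M_0$.
\end{prop}

\begin{proof}
By periodicity it suffices to consider centers in a compact set. Let $A_i$ be
a bubbling sequence. We claim that, given $\varepsilon>0$, for large $R$ and
then large $i$ the connection $A_i$ is gauge equivalent to $A'+b$ with
$\|b\|_*<\varepsilon$.

After rescaling, a subsequence converges to a charge-one $\SU(3)$ instanton
on $S^4$. This limit is the sum of $I$ and a trivial line \cite{AHS}. Hence
$A_i$ is close to $A'$ over $\{|y|\le4R\}$, and its energy outside
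$\{|y|\le R\}$ is $O(R^{-4})+o(1)$. Cut $A_i$ off over $\{2R\le|y|\le3R\}$ so
that it becomes trivial on the inside. The result has small curvature in
$L^2$. It therefore has a gauge in which its connection form is small in
$L^2_{1,\delta}$: use Uhlenbeck's Coulomb gauge on a fixed ball about $z$,
and Proposition \ref{prop:Compact} elsewhere. Over $\{3R<|y|<4R\}$ the inner
and outer gauges differ by a nearly constant map, so they can be patched. The
resulting $b$ is small in $L^4_{0,\delta}$, and
$d_{A'}b=F_{A_i}-F_{A'}-b\wedge b$ is small in $L^2_{0,\delta}$. This proves
the claim.

Consequently, for small $\lambda_0$, Lemma \ref{lem:Inverse} applies with
$\Xi=\su(E_3)$ at every point of $M_0$. It shows that $H^2=0$ and that
$\ell_A$ maps $H^1$ onto a five-dimensional space. Since $\chi=4$ by
\eqref{eq:Indices}, we have $H^0\neq0$, and so the point is reducible.

Thus $M_0$ is an open, regular subset of the five-dimensional $\SU(2)$ moduli
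space, and $(z,\lambda)$ is a local diffeomorphism. It is proper by
Proposition \ref{prop:Compact}. It is therefore a covering of the simply
connected space $\tX\times(0,\lambda_0)$. The solutions $\Theta(0,0)$ show
that there is at least one sheet. A solution $A'+b$ of small scale is joined
to $\Theta(0,0)$ within $M_0$ by the path $\Theta(tb,0)$, $0\le t\le 1$. So
there is only one sheet.
\end{proof}

\subsection{Trivializing the index bundles}

\begin{prop}\label{prop:Exact}
In the situation of Lemma \ref{lem:Inverse}, let $\Xi$ be $\su(E)$ or $E$.
Suppose that $A$ is a smooth $\SU(2)$ connection with $F_A^+=tF^+_{A'}$ for
some $t\in[0,1]$. If $R$ is large, then the ranges of $d_A$ and $P_A$ are
complementary in $C^1\oplus(H\otimes\Xi_z)$. Hence, if $\Gamma_A$ is the left
inverse of $d_A$ which vanishes on the range of $P_A$, then the operator
$(\Gamma_A,\bd_A)$ is invertible.
\end{prop}

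\begin{proof}
Let the background have $\dim H^0=r$. Then $\ker d_A$ has dimension
$(r-1)\rank\Xi$. For any left inverse $\Gamma$, the operator
$(\Gamma,\bd_A)$ therefore has index
$$
8-3r+3(r-1)-5=0\qquad\text{or}\qquad 2-2r+2(r-1)=0,
$$
according as $\Xi=\su(E)$ or $\Xi=E$. Its composite with $d_A\oplus P_A$ is
triangular, with identity diagonal, modulo a compact operator. So
$d_A\oplus P_A$, defined on $C^0/H^0\oplus C^2\oplus T_\Xi$, is Fredholm of
index zero. It suffices to show that it is injective.

Suppose that $(d_A\xi,0)=P_A(\eta,v)$. Applying $\bd_A$ gives
$\eta=F_A^+\cdot\xi$ and $v=0$. We work in the coordinate $y$, and write
$B_R=\{|y|\le R\}$. Since $\Xi$ has no $I$-parallel section over $B_1$, we
have
$$
\|\xi\|_{L^4(B_1)}\le C\|d_A\xi\|_{L^2(B_1)}
$$
for $A=I$, and hence for all $A$ close to $I$ in $L^4$. By the Kato and
Poincar\'e inequalities, the root mean squares of $|\xi|$ over consecutive
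dyadic balls differ by at most $C\|d_A\xi\|_{L^4}$. Thus
$$
\|\xi\|_{L^2(B_{2R})}\le CR^2\log R\,\|d_A\xi\|_{L^4}.
$$
Lemma \ref{lem:Inverse} and \eqref{eq:Error} now give
$$
\|d_A\xi\|_{L^4}\le C\|\eta\|_{L^2}\le CR^{-2}\log R\,\|d_A\xi\|_{L^4}.
$$
For large $R$ this forces $d_A\xi=0$ and $\eta=0$.
\end{proof}

\begin{defn}\label{defn:Filling}
A \emph{filling} is a compact, oriented, smooth four-manifold $Z$ with
$\partial Z=-Y$, together with an $\SU(2)$ bundle $\EE\to Z\times\tX$ and a
continuous family of connections on it, locally given by maps to $\sA_2$.
Over $\partial Z$ we require this to be the family of spliced connections
$A'_{z,\lambda}$, $z\in Y$, for parameters $(R,\lambda)$ to which Proposition
\ref{prop:Exact} applies.
\end{defn}

Over $\partial Z$, Proposition \ref{prop:Exact} identifies
$\ind\sC(\tX,\su(\EE))$ with $T\tX|_Y\oplus\RR$ and trivializes
$\ind\sC(\tX,\EE)$. Let $V$ be a compact, connected, oriented four-manifold
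with $\partial V=Y$, and put $\hZ=V\cup Z$. We extend the two index bundles
over $V$ by $TV\oplus\RR$ and by zero, respectively. This gives classes
$$
\sT\in KO(\hZ),\qquad \sN\in K(\hZ).
$$
The class $\sN$ has rank zero and comes from $K(Z,\partial Z)$, so its
characteristic numbers do not depend on $V$. Since $\EE$ is quaternionic,
$\sN$ is equal to its conjugate, and so $c_1(\sN)$ is torsion.

\section{The circle action}\label{sec:Circle}
This section contains the first step of the proof, which is the following
result.

\begin{thm}\label{thm:Filling}
There is a filling such that, for every $V$, we have $\sT=[T\hZ\oplus\RR]$
and $\ch_2(\sN)[\hZ]=0$.
\end{thm}

\subsection{The configuration space}
The Dirac operator of $X$ twisted by $\CC_\zeta$ is invertible for $\zeta=1$,
and hence for all $\zeta$ outside a discrete set. So for a suitable real
number $\kappa$, the conjugate $D$ of the Dirac operator of $\tX$ by
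$e^{\kappa f}$ is an isomorphism $L^2_1\to L^2$. The operator $D$ is
quaternion-linear. Its coupling $D_A$ to a connection of charge $k$ is
Fredholm, with index $-k$ by excision. Define
$$
\sB=\{(A,\tau):A\in\sA_3,\ \tau\in\det\ind D_A,\ |\tau|=1\}/\sG_3 ,
$$
using a gauge-invariant metric on the determinant line bundle.

The stabilizer of an irreducible connection is the center of $\SU(3)$, and a
central element $u$ acts on $\tau$ by $u^{-1}$. The stabilizer of a reducible
connection is the circle of matrices $\operatorname{diag}(u,u,u^{-2})$. The
two summands have Dirac indices $-1$ and $0$, so this matrix also acts on
$\tau$ by $u^{-1}$. Thus $\sG_3$ acts freely on pairs, and $\sB$ is a Hilbert
manifold.

The circle acts on $\sB$ by rotating $\tau$, and its fixed points are the
reducible connections. At a fixed point it acts on the deformation complex
through the stabilizer. So it acts trivially on the summands $\su(E)$ and
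$\RR$, and with weight $\pm3$ on the summand $E$.

For $A\in\sA_2$, the operator $D_A$ is real and has odd index. Hence
$-1\in\sG_2$ reverses the orientation of its real determinant line. We may
therefore regard $\sB_2=\sA_2/\sG_2$ as the quotient, by a free action of
$\sG_2$, of the space of connections equipped with such an orientation. In
particular, there is a universal $\SU(2)$ bundle $\EE\to\sB_2\times\tX$.

An orientation determines a unit vector $\tau$, and this embeds $\sB_2$ in
$\sB$. The fixed set of $\sB$ is the product of $\sB_2$ with the vector space
$C^1/dC^0$ of abelian connections modulo gauge. It thus deformation retracts
onto $\sB_2$.

On $M_0$ the difference $c(A)-f(z(A))$ is bounded. Using a cutoff function of
the scale, we modify $c$ on a neighborhood of $M$ so that $c(A)=f(z(A))$
whenever $\lambda(A)<\lambda_0/2$. Then
$$
s(A,\tau)=(F_A^+,c(A))
$$
is an equivariant Fredholm section of a Hilbert bundle over an open subset of
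$\sB$. It has the following properties.
\begin{enumerate}
\item[(a)] Its index is $4+1-1=4$.
\item[(b)] Its index bundle is orientable. Indeed, its determinant line is
pulled back from the contractible space $\sA_3$, and $\sG_3$ is connected
because $\pi_0(\sG_3)=\pi_4(\SU(3))=0$.
\item[(c)] By Propositions \ref{prop:Compact} and \ref{prop:Collar}, for
small $\lambda_1$ the zero set of $s$ is the union of a compact set and an
end $Y\times(0,\lambda_1]$. The end consists of fixed points at which $s$
vanishes transversely.
\item[(d)] Over $\sB_2$, the invariant part of the index bundle is
$\ind\sC(\tX,\su(\EE))-\RR$. The summand $\RR$ of $\su(E_3)$ makes no
contribution, since its only cohomology $H^0$ cancels the variation of
$\tau$. The moving part of the index bundle is $\ind\sC(\tX,\EE)$.
\end{enumerate}

\subsection{Localization}

\begin{proof}[Proof of Theorem \ref{thm:Filling}]
By (c), finitely many sections of the Hilbert bundle, vanishing near the end,
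span the cokernel of the linearization of $s$ at every zero. Approximating
them by finite Fourier sums, we obtain a finite-dimensional representation
$O$ of the circle and an equivariant linear map $j$ from $O$ to the space of
sections, with the same two properties. Near $s^{-1}(0)\times\{0\}$, the set
$$
U=\{(p,o)\in\sB\times O:s(p)=j(o)(p)\}
$$
is an orientable manifold of dimension $4+\dim O$ with a circle action. Over
the end it is $Y\times(0,\lambda_1]\times O$.

Replace this end by $V\times O$, with the trivial action on $V$, and call the
result $\widehat U$. The projection $\pi:\widehat U\to O$ is equivariant and
has compact zero set. After shrinking $\widehat U$, we may assume that $\pi$
is a proper map to a ball about the origin.

Write $O=O_0\oplus O_1$, where $O_0$ is the invariant part. Let $\nu$ be the
normal bundle of the fixed set of $\widehat U$. The restriction of $\pi$ to
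the fixed set takes values in $O_0$. The preimage there of a small regular
value is a closed four-manifold
$$
\hZ=V\cup Z .
$$
An orientation of $\widehat U$ induces one of $\hZ$, and we choose it so that
$V$ receives its given orientation.

The manifold $Z$ maps to the fixed set of $\sB$, and so to $\sB_2$. By (d),
$TZ\oplus\RR$ is stably isomorphic to $\ind\sC(\tX,\su(\EE))$. Over
$\partial Z$ this isomorphism is given by the derivative of the center and
scale. Likewise $\nu-O_1$ is $\ind\sC(\tX,\EE)$, up to conjugation, with
weight three. It is extended over $V$ by zero, using the exactness of
$\sC(\tX,E)$ along the collar.

Let $\theta$ be an equivariant Thom class of $O$ supported near the origin.
Then $\pi^*\theta$ has compact support. Its integral over $\widehat U$ lies
in $H^{-4}_{S^1}(\mathrm{pt})$, and so is zero. Let $t$ generate
$H^2_{S^1}(\mathrm{pt})$. The localization formula \cite{AB} gives
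\begin{equation}\label{eq:Localization}
0=\int_{\hZ}\frac{e(O_1)}{e(\nu)}
=\frac{1}{9t^2}\,(c_1^2-c_2)(\nu-O_1)[\hZ].
\end{equation}

It remains to adjust the family over $\partial Z$, which at present consists
of the instantons with center $z\in Y$ and scale $\lambda_1$. These are
joined by short paths in $M_0$ to the solutions $\Theta(0,0)$ built from
$A'_{z,\lambda_1}$. The paths $\Theta(0,rF^+_{A'})$, $0\le r\le1$, then lead
to the spliced connections. We attach these paths to $Z$ as an external
collar. Proposition \ref{prop:Exact} applies along them, so the
identifications of the index bundles are carried to those of Definition
\ref{defn:Filling}. (At an instanton, all choices of $\Gamma$ give invertible
operators, so the choice is immaterial there.)

The pullback of $\EE$ and the spliced bundle could differ by a real line
bundle on the parameter space. However, both are defined for $z$ in a slab
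containing $Y$, and slabs are simply connected. So they are isomorphic, and
we have a filling with $\sT=[T\hZ\oplus\RR]$ and $\sN=\nu-O_1$. Since
$c_1(\sN)$ is torsion, \eqref{eq:Localization} says that
$\ch_2(\sN)[\hZ]=0$.
\end{proof}

\section{The index bundles of a filling}\label{sec:Index}
The second step is a statement in linear index theory which holds for every
filling.

\begin{thm}\label{thm:Index}
For any filling there is a compact, connected, spin four-manifold $V$ with
spin boundary $Y$ such that $w_2(\sT)=0$ and
$$
\bigl(p_1(\sT)+2\ch_2(\sN)\bigr)[\hZ]=3\sigma(V).
$$
\end{thm}

Before proving it, we deduce the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:Main}, given Theorem \ref{thm:Index}]
Take the filling of Theorem \ref{thm:Filling}. Then $\hZ$ is a closed,
smooth, spin four-manifold with $p_1(\hZ)[\hZ]=3\sigma(V)$. By the signature
theorem, $\sigma(V)=\sigma(\hZ)$. By Rokhlin's theorem, this is divisible by
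$16$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Main}]
(1) The group $[S^1\times S^3,G/O]\cong\ZZ$ is detected by the signature, so
a homotopy equivalence $X\to S^1\times S^3$ is normally cobordant to the
identity. The surgery obstruction of the cobordism lies in
$L_5(\ZZ[\ZZ])\cong\ZZ$ and is one eighth of the signature of a
codimension-one section \cite{Shaneson}. It reduces modulo two to $\rho(X)$,
and so is even. It can therefore be removed by summing along circles with
copies of the normal map $S^1\times K3\to S^1\times S^4$, suitably oriented.
Five-dimensional surgery now gives an $s$-cobordism.

(2) Identifying the two ends of such a cobordism gives a homotopy
$S^1\times S^3$ with cross-section $Y$. Attaching a three-handle to a
contractible manifold bounded by $Y\#(-Y)$ gives such a cobordism.

(3) Surgery on the knot gives a homotopy $S^1\times S^3$ in which a
capped-off Seifert hypersurface is a cross-section.
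\end{proof}

\subsection{A closed family}
Since $Z$ is compact, we may cut off the connections along the ends of $\tX$
without changing the family over $\partial Z$. After this homotopy there are
$\SU(2)$ bundles $E_\pm\to Z$ and an integer $n_0$ such that, over
$\{\pm f\ge n_0\}$, the family is the pullback of $E_\pm$ with the product
connection. Over $\partial Z$, both $E_+$ and $E_-$ are $S^+|_Y$.

Choose an integer $n>n_0$ and slabs $\Omega_\pm\Subset\{n_0<\pm f<n\}$. Cap
off the level sets $\{f=\pm n\}$ by simply connected spin four-manifolds
$V_\pm$, extending the spin structure and the metric. This gives manifolds
$$
Q_-=V_-\cup\{f\ge-n\},\qquad Q_+=\{f\le n\}\cup V_+,
$$
$$
\hX=V_-\cup\{|f|\le n\}\cup V_+ .
$$
They are simply connected, by van Kampen's theorem. Topologically, $Q_\pm$ is
a closed four-manifold $\overline Q_\pm$ with a point removed, and
$\hX=\overline Q_-\#\overline Q_+$. Put
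$$
q_\pm=b^+(\overline Q_\pm),\qquad b=b_2(\overline Q_-).
$$

Connected sum with $K3$ or $S^2\times S^2$ changes
$c_2(S^+)=-\frac14(2e+3\sigma)$ by $+1$ or $-1$, respectively. We may
therefore choose $V_+$ so that $S^+\to\hX$ is trivial.

Let $V=V_-\cup\{-n\le f\le0\}\subset\hX$. The complement of $V$ in
$\overline Q_-$ embeds in $S^4$, and so has signature zero. Novikov
additivity gives
\begin{equation}\label{eq:Signature}
\sigma(V)=\sigma(\overline Q_-)=2q_--b .
\end{equation}

We now define a family of $\SU(2)$ connections over $\hX$, parametrized by
$\hZ=V\cup Z$. Over $Z$, we extend the given family across the caps $V_\pm$
by the product connections on $E_\pm$. To a point $z\in V$ we assign the
spliced connection $A'_{z,\lambda}$ on $\hX$. We again denote the resulting
bundle by $\EE\to\hZ\times\hX$. We also extend both $E_+$ and $E_-$ over $V$
by $S^+|_V$.

\subsection{Excision}\label{subsec:Excision}

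\begin{prop}\label{prop:Excision}
In $KO(\hZ)$ and $K(\hZ)$, respectively,
\begin{align*}
\sT&=\ind\sC(\hX,\su(\EE))+q_-\,\su(E_-)+q_+\,\su(E_+),\\
\sN&=\ind\sC(\hX,\EE)+q_-E_-+q_+E_+ .
\end{align*}
\end{prop}

\begin{proof}
We first construct a path of backgrounds on $\tX\sqcup Q_-\sqcup Q_+$, with
$K=Y\subset\tX$. Regard a pair of forms, on the copies of $\Omega_\pm$ in
$\tX$ and in $Q_\pm$, as a single $\RR^2$-valued form on $\Omega_\pm$. Let
$J$ be the rotation of $\RR^2$ by a right angle. Let $\vartheta$ be a smooth
function on $\Omega_\pm$ which is zero near the end facing $Y$ and $\pi/2$
near the other end. For $t\in[0,1]$, let $\sC_t$ be the complex obtained by
replacing $d$ over $\Omega_\pm$ by the flat orthogonal connection
$d+t\,d\vartheta\otimes J$.

When $t=1$, the gauge transformation $e^{\vartheta J}$ removes the extra term
and, up to sign, interchanges the two outer pieces. Therefore
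\begin{equation}\label{eq:Ends}
\begin{aligned}
\sC_0&=\sC(\tX,\RR)\oplus\sC(Q_-,\RR)\oplus\sC(Q_+,\RR),\\
\sC_1&\cong\sC(\hX,\RR)\oplus\sC(\tX,\RR)\oplus\sC(\tX,\RR).
\end{aligned}
\end{equation}

For every $t$ we have $H^0(\sC_t)\cong\RR^3$, and the value of an element of
$H^0$ along $K$ can be prescribed. We also have $H^1(\sC_t)=0$. Indeed, a
one-cocycle is closed, by Stokes' theorem. Choose a primitive over the middle
part of $\tX$, extend it over $\Omega_\pm$, and then extend it over the
remaining pieces. This is possible because all the pieces are simply
connected and each remaining piece is attached along a single slab.

Since $\chi(\sC_t)$ is constant, so is $\dim H^2(\sC_t)$. By \eqref{eq:Ends}
and Lemma \ref{lem:Linear},
$$
\dim H^2(\sC(Q_-,\RR))+\dim H^2(\sC(Q_+,\RR))=b^+(\hX)=q_-+q_+ .
$$
If $\omega$ is a closed, compactly supported two-form on $Q_\pm$ and
$\omega^+=d^+a$ with $a\in C^1$, then $\int\omega^2=\int(\omega-da)^2\le0$.
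So $\dim H^2(\sC(Q_\pm,\RR))\ge q_\pm$, and equality must hold.

Choose a continuous path of complements $H_t$, and of right inverses $P_0$,
which respect the splittings \eqref{eq:Ends} at $t=0,1$. Choose a continuous
identification $H_t\cong\RR^{q_-}\oplus\RR^{q_+}$ which at $t=0$ is given by
the summands $Q_-$ and $Q_+$.

By attaching a further collar to $Z$, we may increase $R$ and decrease
$\lambda$ over $\partial Z$ without changing $\sT$ or $\sN$. We can thus
assume that Proposition \ref{prop:Exact} applies to all the backgrounds
$\sC_t$, and also to $\sC(\hX,\RR)$ with $K=V$.

Let $\Xi$ be $\su(\EE)$ or $\EE$, and let $\Xi_\pm$ be $\su(E_\pm)$ or
$E_\pm$ accordingly. Over $Z$, place the family $\Xi$ on $\tX$ and the
product families $\Xi_\pm$ on $Q_\pm$, and couple them over $\Omega_\pm$ as
above. This gives a family of Fredholm sequences over $Z\times[0,1]$. The
connections over the middle part of $\tX$ are irreducible, so $H^0$ has
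constant rank.

Add the bundle $\Xi_-^{q_-}\oplus\Xi_+^{q_+}$ to $C^1$. Over
$\partial Z\times[0,1]$ this bundle is $H_t\otimes\Xi_z$, and we map it to
$C^2$ as in the definition of $\bd_A$. We extend this finite-rank map over
$Z\times[0,1]$, taking it at $t=0$ to be the inclusion into the summands for
$Q_\pm$. Proposition \ref{prop:Exact} identifies the index bundle over
$\partial Z\times[0,1]$ with $T_\Xi$. Extending by $T_\Xi$ over $V$, we
obtain a class on $\hZ$ which is independent of $t$.

At $t=0$, the operators coming from $Q_\pm$ are invertible over all of $Z$,
so the class is $\sT$ or $\sN$. At $t=1$, the operators coming from the two
copies of $\tX$ are invertible over all of $Z$. What remains over $Z$ is
$\sC(\hX,\Xi)$, enlarged by $\Xi_-^{q_-}\oplus\Xi_+^{q_+}$. This enlarged
family is defined over the whole of $\hZ$. By Proposition \ref{prop:Exact}
for $\hX$, the identification of its index bundle with $T_\Xi$ extends from
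$\partial Z$ over $V$. So the class at $t=1$ is
$\ind\sC(\hX,\Xi)+q_-\Xi_-+q_+\Xi_+$.
\end{proof}

\subsection{Characteristic classes}

\begin{proof}[Proof of Theorem \ref{thm:Index}]
The connections of the closed family have $H^0=0$, so $\ind\sC(\hX,\Xi)$ is
the index bundle of the operators $d_A^*\oplus d_A^+$. Their symbol is
Clifford multiplication
$$
\operatorname{Hom}_{\mathbb H}(S^+,S^-)\otimes\Xi\to
\operatorname{Hom}_{\mathbb H}(S^+,S^+)\otimes\Xi .
$$
A trivialization of $S^+\to\hX$ in the first argument makes this symbol
quaternion-linear. Hence $\ind\sC(\hX,\su(\EE))$ is the real class underlying
a quaternionic virtual bundle, and so it is spin. The bundles $\su(E_\pm)$
are also spin. Proposition \ref{prop:Excision} now gives $w_2(\sT)=0$.

We next compute $c_2(\EE)$. Put $x=c_2(E_+)[\hZ]$. Over $\hZ$ times the part
of $\hX$ beyond $\{f=n_0\}$, the bundle $\EE$ is the pullback of $E_+$. The
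part of $\hX$ beyond $\{f=-n_0\}$ lies in $V$. Over $\hZ$ times this part,
$\EE$ is the pullback of $E_-$ with a unit of charge inserted along the
diagonal $\Delta$. There we have
$$
c_2(\EE)=c_2(E_-)+\operatorname{PD}[\Delta].
$$
Restricting to $\hZ\times\{\mathrm{pt}\}$, for a point in each of the two
parts, we find
\begin{equation}\label{eq:Jump}
c_2(E_-)[\hZ]=x-1 .
\end{equation}

Let $\Sigma_1,\dots,\Sigma_b$ be a basis of $H_2(\overline Q_-)$, represented
by cycles beyond $\{f=-n_0\}$. These cycles lie in $V$, and so in both $\hX$
and $\hZ$. Let $\alpha^i\in H^2(\hX)$ be the dual classes which vanish on
$H_2(\overline Q_+)$, and let $\mathrm{vol}$ be the positive generator of
$H^4(\hX)$. As $\hX$ has no odd cohomology, the description above gives the
K\"unneth decomposition
$$
c_2(\EE)=c_2(E_+)\otimes1
+\sum_i\operatorname{PD}_{\hZ}[\Sigma_i]\otimes\alpha^i
+1\otimes\mathrm{vol}.
$$
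The matrices $(\Sigma_i\cdot\Sigma_j)$ and $(\alpha^i\alpha^j[\hX])$ are
inverse to each other. Hence
\begin{equation}\label{eq:Square}
c_2(\EE)^2[\hZ\times\hX]=2x+b .
\end{equation}

For a complex coefficient bundle $\Xi$, the index theorem for families
\cite{AS} gives
$$
\ch\ind\sC(\hX,\Xi)
=-\bigl(\ch(\Xi)\,(2+(1+q_-+q_+)\mathrm{vol})\bigr)/[\hX].
$$
The Chern characters we need are
$$
\ch(\EE)=2-c_2+\tfrac1{12}c_2^2,\qquad
\ch(\su(\EE)\otimes\CC)=3-4c_2+\tfrac43c_2^2,
$$
where $c_2=c_2(\EE)$. Recall also that $p_1(\sT)=\ch_2(\sT\otimes\CC)$.
Proposition \ref{prop:Excision}, together with \eqref{eq:Jump} and
\eqref{eq:Square}, now yields
\begin{align*}
\ch_2(\sN)[\hZ]
&=-\tfrac16(2x+b)+(1+q_-+q_+)x-q_-(x-1)-q_+x\\
&=\tfrac23x-\tfrac16b+q_-,\\
p_1(\sT)[\hZ]
&=-\tfrac83(2x+b)+4(1+q_-+q_+)x-4q_-(x-1)-4q_+x\\
&=-\tfrac43x-\tfrac83b+4q_- .
\end{align*}
Adding twice the first expression to the second eliminates $x$ and leaves
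$6q_--3b$. By \eqref{eq:Signature}, this is $3\sigma(V)$.
\end{proof}

\begin{rmk}
The signs can be checked on the standard $S^1\times S^3$. There we may take
$Z$ to be a four-ball, so that $\hZ=\overline Q_-$ and $E_-=S^+$. If
$\overline Q_-$ is a $K3$ surface, then $(b,q_-,x)=(22,3,1)$, and the
formulas give $\ch_2(\sN)=0$ and $p_1(\sT)=-48$. If it is $S^2\times S^2$,
then $(b,q_-,x)=(2,1,-1)$, and both numbers vanish. For a general $X$, index
theory leaves the integer $x$ undetermined, and it is the $\SU(3)$ moduli
space which fixes its value.
\end{rmk}

\end{document}
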